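\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{property}{Property}
\newcommand{\example}[3]{\medskip\noindent{\bf Example #1.} ({\it #2}) #3 \qed\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\need}{need}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

\title{Optimal Contention Resolution for Intersections of Many Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much weight is lost when a fractional point satisfying $k$ matroid constraints is rounded independently and the sample is then made feasible. The worst-case loss is the \emph{correlation gap} of the constraints, and it determines the best balance of a contention resolution scheme. The best guarantee known for general matroids was $(1-e^{-k})/k$. For all sufficiently large $k$ we prove the guarantee $(1-e^{-\rho})/\rho$, with $\rho=k-1$ for the intersection of $k$ arbitrary matroids and $\rho=k-1+1/k$ for $k$-matchoids. Both constants are exactly optimal whenever $k-1$ is a prime power. As a consequence we obtain, for these $k$, the exact ratio between the prophet's value and its standard ex-ante relaxation.
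\end{abstract}

\section{Introduction}
Many algorithms for packing problems solve a linear relaxation, sample every element independently with its fractional value, and then discard elements until the sample is feasible. If $x$ is the fractional solution, $R(x)$ the sample and $w\ge0$ the weights, the most that such an algorithm can collect is
\begin{equation}\label{eq:value}
\E\big[\max\{w(I): I\subseteq R(x),\ I \text{ feasible}\}\big].
\end{equation}
A \emph{contention resolution scheme} is a rule for the discarding step. It is \emph{$c$-balanced} if it keeps every element $e$ with probability at least $cx_e$. Chekuri, Vondr\'ak and Zenklusen \cite{cvz14} introduced these schemes. They showed that the best balance is the worst ratio of \eqref{eq:value} to $w\cdot x$, a polyhedral form of the correlation gap of Agrawal, Ding, Saberi and Ye \cite{adsy}.

For one matroid the best balance is $1-1/e$ \cite{cvz14}. For the intersection of $k$ matroids, combining one scheme per matroid gives about $1/(ek)$ \cite{cvz14}. The bound $1/(k+1)$ appears in the work of Yan \cite{yan} on the correlation gap, and Adamczyk and W{\l}odarczyk \cite{aw} achieve it in random order. Recently MacRury, Nuti and Vondr\'ak \cite{mnv} obtained $(1-e^{-k})/k$, again in random order, and for the wider class of $k$-matchoids. To our knowledge nothing better was known for general matroids, even offline. Improvements were known for matchings in graphs \cite{bz,nv} and hypergraphs \cite{mmz}, where all conflicts are between pairs of elements.

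On the other side, the balance cannot exceed the reciprocal of the integrality gap. For hypergraph matching this gap is at most $k-1+1/k$, and at most $k-1$ in the $k$-partite case, with equality for instances built from projective planes \cite{furedi,fks,chanlau}. Cong and Zhao \cite{cz} recently extended the first bound to weighted matchoids. Sampling causes a further loss, which might be larger on other instances or for richer matroids. We show that for large $k$ the planes remain the worst case. Our results are as follows.

\begin{itemize}
\item {\it Matroid intersection:} For all $k\ge k_0$, the intersection of $k$ arbitrary matroids has a scheme of balance $(1-e^{-(k-1)})/(k-1)$.
\item {\it Matchoids:} For all $k\ge k_0$, every $k$-matchoid has a scheme of balance $(1-e^{-\rho})/\rho$, where $\rho=k-1+1/k$.
\item {\it Optimality:} Neither constant can be improved when a projective plane of order $k-1$ exists. This determines the optimal balance, and the ratio of the prophet's value to the ex-ante relaxation, for infinitely many $k$.
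\end{itemize}
Here $k_0$ is a large absolute constant that we have not tried to optimize; small $k$ remains open. Our schemes are offline, and we make no claim about monotonicity or running time.

Section 2 gives the definitions and the extremal examples. Section 3 states the main theorem and its consequences, and Section 4 proves it. Some facts about a single matroid, and one inequality for hypergraphs, are proved in the appendices.

\section{Correlation Gap and Contention Resolution}\label{sec:gap}
A \emph{$k$-matchoid} on a finite set $E$ is a finite family of matroids $M_v$ on sets $E_v\subseteq E$, such that each element lies in at most $k$ of the sets. We write $v\ni e$ for $e\in E_v$. A set $I$ is \emph{feasible} if every $I\cap E_v$ is independent in $M_v$. After adding free matroids on single elements, we may assume that each element lies in exactly $k$ sets. A \emph{$k$-matroid intersection} is the case of $k$ matroids with $E_v=E$.

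Let $P(M)$ be the independent set polytope of $M$. As in \cite{aw,mnv}, fractional solutions are points of the standard relaxation
\[
\PP=\{x\in[0,1]^E:\ x|_{E_v}\in P(M_v)\text{ for all }v\}.
\]
Let $f_w(S)$ be the largest weight of a feasible subset of $S$. The \emph{correlation gap} of $\PP$ is
\[
\kappa=\sup_{x\in\PP,\ w\ge0}\ \frac{w\cdot x}{\E[f_w(R(x))]}.
\]
Every distribution with marginals $x$ has $\E[f_w]\le w\cdot x$, so $\kappa$ also bounds the advantage of any correlated distribution over the independent one.

For fixed $x$, the vectors of selection probabilities that schemes can achieve form a closed, convex, down-closed set. By separation, this set contains $cx$ if and only if $\E[f_w(R(x))]\ge c\,w\cdot x$ for all $w\ge0$. Hence the best balance is $1/\kappa$ \cite{cvz14}.

The following examples are the classical integrality gap instances \cite{furedi,chanlau}, with each element split into many copies of small probability as in \cite{adsy}.

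\example{1}{Matchoids}{Take a projective plane of order $k-1$. The elements are its $k^2-k+1$ lines, and each point imposes a rank-one matroid on the $k$ lines through it. The vector $x_e=1/k$ lies in $\PP$ and has total $\rho=k-1+1/k$. Split every line into the same number of parallel copies, sharing $x_e$ equally, and let $n$ be the total number of copies. Any two lines meet, so with unit weights $\E[f_w(R(x))]=1-(1-\rho/n)^n$. This tends to $1-e^{-\rho}$, while $w\cdot x=\rho$.}

\example{2}{Matroid intersection}{Remove one point of the plane and the $k$ lines through it. These lines divide the other points into $k$ parts, and each of the remaining $(k-1)^2$ lines has one point in each part. The constraint is now an intersection of $k$ partition matroids. The vector $x_e=1/(k-1)$ lies in $\PP$, and the same calculation applies with $\rho=k-1$.}

\section{The optimal constant}
From now on, let
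\[
\rho=\begin{cases}k-1&\text{for $k$-matroid intersections,}\\ k-1+1/k&\text{for $k$-matchoids,}\end{cases}
\qquad c=\frac{1-e^{-\rho}}{\rho}.
\]
A \emph{Poisson sample} of intensity $x$ places a Poisson number of points, with mean $x_e$, independently on each element $e$. An element is present if it receives a point. This has probability $1-e^{-x_e}\le x_e$, so lower bounds for the Poisson sample also hold for $R(x)$.

\begin{theorem}\label{th:main}
There is an absolute constant $k_0$ with the following property. Let $k\ge k_0$, $x\in\PP$ and $w\ge0$, and let $R$ be the set of elements present in a Poisson sample of intensity $x$. Then $\E[f_w(R)]\ge c\,w\cdot x$.
\end{theorem}

We record two consequences before turning to the proof.

\subsection{Contention resolution}
The equivalence and the examples of Section \ref{sec:gap} give the following.
\begin{corollary}
For $k\ge k_0$, every $k$-matroid intersection and every $k$-matchoid has a $c$-balanced contention resolution scheme for $\PP$, with the respective value of $c$. If a projective plane of order $k-1$ exists, in particular if $k-1$ is a prime power, then no larger constant is valid for either class.
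\end{corollary}

\subsection{The prophet and the ex-ante relaxation}
Suppose the weights $W_e\ge0$ are independent random variables with finite support. The prophet's value is $\E[f_W(E)]$. Its ex-ante relaxation over $\PP$ \cite{mnv} is the maximum of $\sum_{e,t}t\,x_{e,t}$ subject to $0\le x_{e,t}\le\Pr(W_e=t)$ and $(\sum_tx_{e,t})_e\in\PP$.

\begin{corollary}
For $k\ge k_0$, the prophet's value is at least $c$ times the ex-ante relaxation. This is best possible when a projective plane of order $k-1$ exists.
\end{corollary}
\begin{proof}
Replace $e$ by parallel copies $(e,t)$ of weight $t$ and intensity $x_{e,t}$. The heaviest copy of $e$ in a Poisson sample is stochastically dominated by $W_e$, so Theorem \ref{th:main} gives the bound. Examples 1 and 2 with Bernoulli weights show tightness.
\end{proof}

\section{Proof of Theorem \ref{th:main}}
Accepting an element forces us to delete at most one unit of fractional mass in each of its $k$ matroids. We need to pay for only $\rho$ units. To make up the difference we prove a stronger statement by induction, in which the capacity freed by a deletion earns a small credit.

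We first treat instances that contain a \emph{cluster}: a set of mass about $k$, with nearly maximal weights, in which most pairs are parallel in some matroid (Lemma \ref{lem:cluster}). There we reveal the whole cluster at once. We then show that if no single element can be accepted profitably, a cluster must exist (Lemmas \ref{lem:second} and \ref{lem:find}).

All constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and $k$ is sufficiently large. In particular $1\le ck\le1+2/k$. For a vector $b$ we write $b(U)=\sum_{e\in U}b_e$ and $|b|$ for its total, and $b|_Y$ is $b$ with the coordinates outside $Y$ set to zero. Products of vectors are coordinatewise.

\paragraph{One matroid:}
Let $M$ have rank function $r$. We keep contracted elements as loops, so for an independent set $J$ we have $P(M/J)=\{b\ge0: b+1_J\in P(M)\}$. For $b\ge0$ put
\[
\need_M(J,b)=\max_{U\supseteq J}\big(|J|+b(U)-r(U)\big).
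\]
We write $\need_M(h,b)$ when $J=\{h\}$, and define it to be $1$ if $h$ is a loop. Appendix \ref{app:matroid} proves the next three properties.

\begin{property}\label{p:need}
Every maximal vector of $P(M/J)$ below $b$ has total $|b|-\need_M(J,b)$. For any set $Y$, one of these vectors removes exactly $\need_M(J,b|_Y)$ from the coordinates in $Y$. If $b\in P(M)$, then $\need_M(h,b)\le1$.
\end{property}

\begin{property}\label{p:kernel}
For $y\in P(M)$ there is a symmetric matrix $K$, indexed by the support of $y$ and with entries in $[0,1]$, such that:
(i) $\sum_fy_fK(e,f)\le1$;
(ii) $(1-K(e,\cdot))\,y\in P(M/e)$;
(iii) $K(e,f)=1$ if $e$ and $f$ are equal or parallel;
(iv) $K(e,f)=0$ if some set $T$ with $y(T)=r(T)$ contains exactly one of $e,f$.
\end{property}

\begin{property}\label{p:spare}
Let $b,p\ge0$ with $b+p\in P(M)$, and let $Y$ be any set. There is a vector $z$ with $0\le z\le\frac14b|_Y$, $\ b+z\in P(M)$ and
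$|z|=\frac14\sum_fp_f\need_M(f,b|_Y)$.
\end{property}

Property \ref{p:spare} says that if removed elements would still displace mass from $Y$, then their removal has freed capacity on $Y$.

\paragraph{The potential:}
Fix $\delta=1/100$ and $\eta=\delta c/k$. A \emph{state} consists of a positive vector $x$ and numbers $\zeta^v_e\in[0,1]$, for $v\ni e$, such that each vector $y^v=(x_e(1+\zeta^v_e))_{e\in E_v}$ lies in $P(M_v)$. Elements of mass zero are discarded. Define
\[
\phi_e=w_e\Big(c+\eta\sum_{v\ni e}\big(\zeta^v_e-\tfrac12(\zeta^v_e)^2\big)\Big),\qquad \Phi=\sum_ex_e\phi_e,
\]
and let $V=\E[f_w(R)]$ for the Poisson sample of intensity $x$. We will show that
\begin{equation}\label{eq:claim}
V\ge\Phi\quad\text{in every state.}
\end{equation}

For the rest of this section, fix a counterexample to \eqref{eq:claim} with the fewest elements, within the class under consideration. Both classes are closed under deletion and contraction. Choose $\zeta$ to maximize $\Phi$ for the given $x$. Put $s_e=\frac1k\sum_{v\ni e}\zeta^v_e$, and scale the weights so that
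\begin{equation}\label{eq:norm}
\max_e\ w_e(1+s_e/4)=1 .
\end{equation}
Let $K_v$ be the matrix of Property \ref{p:kernel} for $y^v$, extended by zero. Two elements are \emph{adjacent} if they are equal, or parallel in some $M_v$. An element is \emph{heavy} if $w_e\ge1-\delta$. Finally, put
\[
t^v_e=w_e(1-\zeta^v_e),\qquad D_v=\{e\in E_v:\ t^v_e\ge1-\delta\}.
\]
The elements of $D_v$ are heavy and have $\zeta^v_e\le\delta$.

\paragraph{Deletions:}
For a feasible set $J$, write $M_v/J$ for $M_v/(J\cap E_v)$. A \emph{deletion for $J$} is a vector $\alpha\in[0,1]^E$ with $(1-\alpha)y^v\in P(M_v/J)$ for all $v$. Its \emph{cost} is $\phi(\alpha)=\sum_e\alpha_ex_e\phi_e$. Then $((1-\alpha)x,\zeta)$ is a state of the contracted instance, with potential $\Phi-\phi(\alpha)$.

We usually build a deletion by removing mass from each $y^v$ separately, and letting $\alpha_e$ be the largest fraction removed from $e$. The cost is then at most the sum of the separate costs. One unit of $y^v_e$ costs $\phi_e/(1+\zeta^v_e)$, which we call its \emph{price}.

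Minimality is used as follows. Suppose we inspect part of the sample and select $J$ from it. Let $\alpha$ be a deletion for $J$ that removes all the inspected intensity and at least one whole element. The uninspected points contain an independent Poisson sample of intensity $(1-\alpha)x$. So the conditional expectation of $f_w(R)$ is at least
\begin{equation}\label{eq:continue}
w(J)+\Phi-\phi(\alpha),
\end{equation}
plus any increase in potential that we obtain by enlarging $\zeta$ in the new state.

\begin{lemma}\label{lem:price}
We have $cw_e\le\phi_e\le c(1+w_e)/2\le c$. Moreover:
\begin{enumerate}
\item[(a)] The price of $y^v_f$ is at most $c$, and at most $c(1-\delta/2)$ if $f\notin D_v$.
\item[(b)] If $K_v(h,f)>0$, the price of $y^v_f$ is at most $c(1-\zeta^v_h/2)$.
\item[(c)] After a deletion $\alpha$, adding a vector $0\le z\le\frac14((1-\alpha)y^v)|_{D_v}$ to $(1-\alpha)y^v$ keeps $\zeta^v\le1$ and raises the potential by at least $\eta|z|/2$.
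\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:norm}, $w_es_e\le4(1-w_e)$. Hence $\phi_e\le c(w_e+\delta w_es_e)\le c(1+w_e)/2$. Since $1/(1+\zeta)\le1-\zeta/2$ on $[0,1]$ and $w_f\le1$, the price of $y^v_f$ is at most $c(1+t^v_f)/2$. This gives (a), and also (b) when $\zeta^v_h=0$.

Let $\zeta^v_h>0$. For (b) it suffices to show $t^v_f\le t^v_h$, because $t^v_h\le1-\zeta^v_h$. This is clear if $f=h$ or $\zeta^v_f=1$. Otherwise Property \ref{p:kernel}(iv) lets us move a little mass from $y^v_h$ to $y^v_f$ with $x$ fixed. The move changes $\Phi$ at rate $\eta(t^v_f-t^v_h)$, which is nonpositive by the choice of $\zeta$.

In (c), the values $\zeta^v_f$ that change stay below $\delta+(1+\delta)/4<0.27$. So each added unit earns at least $0.73\,\eta w_f\ge\eta/2$.
\end{proof}

\subsection{Instances with a cluster}
For $C\subseteq E$ put
\[
\inn_C(e)=\sum_{v\ni e}\sum_{f\in C}x_fK_v(e,f)\in[0,k],\qquad
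a_C(e)=x(\{f\in C: f\text{ is not adjacent to }e\}).
\]
Write $\mu=x(C)$, and let a bar denote the average over $h\in C$ with probabilities $x_h/\mu$. We call $C$ a \emph{cluster} if:
\begin{enumerate}
\item[(C1)] $\mu=k+O(1)$, $\ \bar w=1-O(1/k)$, and the average $\bar a$ of $a_C$ is $O(1)$;
\item[(C2)] every $h\in C$ is heavy and has $\inn_C(h)\ge0.4k$;
\item[(C3)] every heavy $f\notin C$ has $\inn_C(f)\le0.6k$.
\end{enumerate}
The constants in (C1) are those produced by Lemma \ref{lem:find}, whose proof does not use this subsection.

For $h\in C$ and $v\ni h$, the \emph{$v$-class} of $h$ consists of the elements of $C$ that are equal or parallel to $h$ in $M_v$. Its $x$-mass is at most $1$, and we write it as $1-d_v(h)$. Put $d(h)=\sum_{v\ni h}d_v(h)$. Then $d(h)\le k-\mu+a_C(h)$, so a cluster has $\bar d=O(1)$. The next property is a stable form of F\"uredi's bound \cite{furedi} on intersecting hypergraphs, and is proved in Appendix \ref{app:furedi}.

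\begin{property}\label{p:furedi}
If $\bar d\le k/2$, then $\rho-\mu\ge(1-5/k)\bar d-2\bar a$.
\end{property}

\begin{lemma}\label{lem:cluster}
If there is a cluster, then $V\ge\Phi$.
\end{lemma}
\begin{proof}
We inspect the whole sample on $C$ and delete all of $C$. Let $\bar\zeta$ be the average of $\sum_{v\ni h}\zeta^v_h$. The potential that remains is
\begin{equation}\label{eq:phi0}
\Phi_0\ \ge\ \Phi-c\mu\bar w-\eta\mu\bar\zeta\ \ge\ \Phi-c\mu\bar w-c\bar\zeta/50 .
\end{equation}
Put $b^v=y^v|_{E\setminus C}$ and $n_v(h)=\need_{M_v}(h,b^v|_{D_v})$, and let $n(h)=\sum_{v\ni h}n_v(h)$. By Property \ref{p:kernel},
\begin{equation}\label{eq:needh}
n_v(h)\ \le\ \need_{M_v}(h,b^v)\ \le\ \sum_{f\notin C}y^v_fK_v(h,f)\ \le\ d_v(h)-\xi_v(h),
\end{equation}
where $\xi_v(h)$ is the sum of $x_e\zeta^v_e$ over the $v$-class of $h$. In particular $\bar n\le\bar d$.

If the sample on $C$ is nonempty, we select a uniformly random point $h$ of it. Its law is $x_h/\mu$. We describe two ways of making room for $h$ outside $C$. The \emph{expense} of each is its cost minus the credit that we claim from Lemma \ref{lem:price}(c).

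\medskip\noindent{\it First way.}
For each $v\ni h$, use Property \ref{p:need} to remove at most $d_v(h)$ from $b^v$, of which $n_v(h)$ lies on $D_v$. By Lemma \ref{lem:price}(a), the expected expense is at most
\begin{equation}\label{eq:way1}
c\big(\bar d-\tfrac\delta2(\bar d-\bar n)\big).
\end{equation}

\noindent{\it Second way.}
Use $\alpha_f=\max_vK_v(h,f)$ for $f\notin C$. By \eqref{eq:needh} and Lemma \ref{lem:price}(b), the cost in $M_v$ is at most
\[
c\,(1-\zeta^v_h/2)\big(d_v(h)-\xi_v(h)\big)\ \le\ c\big(d_v(h)-\max\{\xi_v(h),\ d_v(h)\zeta^v_h/2\}\big).
\]
Sum the maximum over one $v$-class, with weights $x_h$. Use its first term if the class has mass at least $1/2$, and its second term otherwise. In both cases the sum is at least $\frac14\sum x_h\zeta^v_h$. So the expected cost is at most $c(\bar d-\bar\zeta/4)$.

We now collect credit. For each $v$, divide the $v$-classes greedily into ten groups of mass at most $\mu/10+1$. Let $A_v$ be the union of the group with the largest sum of $x_fn_v(f)$. Apply Property \ref{p:spare} with $b=y^v|_{E\setminus A_v}$, $p=x|_{A_v}$ and $Y=D_v\setminus C$. It gives vectors $z^v\le\frac14b^v|_{D_v}$, which do not depend on $h$, such that
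\begin{equation}\label{eq:z}
y^v|_{E\setminus A_v}+z^v\in P(M_v),\qquad \frac{\mu\bar n}{40}\le\sum_v|z^v|\le\frac{\mu\bar n}4 .
\end{equation}

If $h\notin E_v$, we can add all of $(1-\alpha)z^v$ to $(1-\alpha)b^v$. If $h\in A_v$, we add nothing. If $h\in E_v\setminus A_v$, the vector in \eqref{eq:z} still carries the $v$-class of $h$. Thus $(b^v+z^v)(U)+1-d_v(h)\le r_{M_v}(U)$ for all $U\ni h$, that is, $\need_{M_v}(h,b^v+z^v)\le d_v(h)$. Extend $(1-\alpha)b^v$ to a maximal vector of $P(M_v/h)$ below $(1-\alpha)(b^v+z^v)$. By Property \ref{p:need}, this adds all but at most $d_v(h)$ of $(1-\alpha)z^v$.

Each $f$ in the support of $z^v$ is heavy and outside $C$, so (C3) gives $\E[\alpha_f]\le\inn_C(f)/\mu\le0.7$. Also $\Pr(h\in A_v)\le0.2$. The expected mass added is therefore at least $0.1\sum_v|z^v|-\bar d$. We claim $\eta/2$ per unit, so the expected expense is at most
\begin{equation}\label{eq:way2}
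c\big(\bar d-\bar\zeta/4-\delta\bar n/1000+O(\bar d/k)\big).
\end{equation}

\noindent{\it The value of selecting one element.}
Choose between the two ways with a fair coin. By \eqref{eq:way1} and \eqref{eq:way2}, the expected expense is at most $c((1-\gamma)\bar d-\bar\zeta/8)$, where $\gamma=\delta/4000$. Let $Z=\Phi_0$ if the sample on $C$ is empty, and otherwise let $Z$ be $\Phi_0+w_h$ minus the expense. By \eqref{eq:continue}, $Z$ is a lower bound on the conditional expectation of $f_w(R)$. By \eqref{eq:phi0},
\[
\E[Z]-\Phi\ \ge\ \bar w\,(1-e^{-\mu}-c\mu)-c(1-\gamma)\bar d .
\]
The function $1-e^{-t}-ct$ vanishes at $t=\rho$ and has derivative $e^{-t}-c$. By (C1), the first term on the right is thus $\theta c(\rho-\mu)$ with $1-O(1/k)\le\theta\le1$. Property \ref{p:furedi} now gives
\begin{equation}\label{eq:single}
\E[Z]-\Phi\ \ge\ c\big(\gamma-O(1/k)\big)\bar d-2c\bar a .
\end{equation}
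The credit claimed is at most $\eta\mu\bar n/8=O(1/k)$, so we always have $Z\le\Phi_0+1.01$.

\medskip\noindent{\it Selecting two elements.}
It remains to recover $2c\bar a$. For $h,f\in C$ and $v\ni h$, let $\tau_v(h,f)$ be the sum of $x_eK_v(e,f)$ over the $v$-class of $h$, and put $\tau=\sum_{v\ni h}\tau_v$. Call two non-adjacent elements of $C$ a \emph{good pair} if they can be named $h,f$ so that $d(h)\le k/10$ and $\tau(h,f)\le k/10$.

A good pair is feasible, and we bound the cost of making room for it. For $v\ni f$ put $o_v=1-\sum_{e\in C}x_eK_v(f,e)$. A matroid containing only $f$ needs to lose at most $o_v$, and one containing only $h$ at most $d_v(h)$. Suppose $M_v$ contains both, and let $U$ be a flat containing $h$ and $f$. It contains the $v$-class of $h$, so Property \ref{p:kernel}(i) and (ii) give
\[
r_{M_v}(U)\ \ge\ 1+\sum_{e\in U}y^v_e\big(1-K_v(f,e)\big)\ \ge\ 1+\big(b^v(U)-o_v\big)+\big(1-d_v(h)-\tau_v(h,f)\big).
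\]
Hence $\need_{M_v}(\{h,f\},b^v)\le o_v+d_v(h)+\tau_v(h,f)$. By (C2), $\sum_{v\ni f}o_v\le0.6k$. The total mass to be removed is therefore at most $0.8k$, at a cost of at most $0.81$. Whenever the sample contains a good pair, we select it and obtain at least $\Phi_0+1.98-0.81\ge Z+0.1$. Consequently
\begin{equation}\label{eq:pair}
V\ \ge\ \E[Z]+0.1\Pr(\text{the sample contains a good pair}).
\end{equation}

Give an ordered pair $(h,f)$ the mass $x_hx_f$, and let $Q$ be the mass of the good ordered pairs. The non-adjacent pairs have mass $\mu\bar a$. Those with $d(h),d(f)>k/10$ have mass at most $(10\mu\bar d/k)^2=O(\bar d)$. For $e$ in a $v$-class, Property \ref{p:kernel}(i) and (iii) bound the sum of $x_fK_v(e,f)$ over $f$ outside that class by $d_v(e)$. So the sum of $x_hx_f\tau(h,f)$ over non-adjacent pairs is at most $\mu\bar d$, and those with $\tau>k/10$ in either order have mass $O(\bar d)$. Thus
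\begin{equation}\label{eq:Q}
\bar a-O(\bar d/k)\ \le\ Q/\mu\ \le\ \bar a=O(1).
\end{equation}

Let $X$ count the ordered pairs of sample points that form a good pair. Then $\E[X]=Q$. Splitting $X^2$ according to whether two pairs share no, one or two points gives $\E[X^2]\le Q^2+4\mu Q+2Q$. Hence $\Pr(X>0)\ge Q/(Q+4\mu+2)=\Omega(Q/\mu)$. Together with \eqref{eq:single}, \eqref{eq:pair} and \eqref{eq:Q}, this yields
\[
V-\Phi\ \ge\ c\big(\gamma-O(1/k)\big)\bar d+\big(\Omega(1)-2c\big)Q/\mu\ \ge\ 0. \qedhere
\]
\end{proof}

\subsection{Finding a cluster}
We first observe that in our counterexample every element $h$ satisfies
\begin{equation}\label{eq:star}
\E[f_w(R)\mid h\in R]<\Phi+c .
\end{equation}
Indeed, minimality gives $\E[f_w(R)\mid h\notin R]\ge\Phi-x_h\phi_h\ge\Phi-cx_h$. If \eqref{eq:star} failed, we would have $V\ge\Phi+c(1-e^{-x_h}-x_he^{-x_h})\ge\Phi$.

The next lemma shows that when accepting $h$ nearly pays for itself, most of the deleted mass of high weight is adjacent to $h$. This is how pairwise conflicts emerge from general matroids.

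\begin{lemma}\label{lem:second}
Let $\alpha$ be a deletion for $\{h\}$. Put $\lambda=\phi(\alpha)+c-w_h$, $\ b^v=(1-\alpha)y^v$, and
$\nu(f)=\sum_{v\ni f}\need_{M_v/h}(f,b^v|_{D_v})$. Then $\lambda>0$, and:
\begin{enumerate}
\item[(a)] $\sum_f\alpha_fx_f\nu(f)=O(\lambda k^2+k)$.
\item[(b)] The sum of $\alpha_fx_f$ over all $f$ that are not adjacent to $h$ and have $w_f\ge1-\delta/10$ is $O(\lambda k+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $h\in R$, bound \eqref{eq:continue} yields the value $\Phi+c-\lambda$. By \eqref{eq:star}, $\lambda>0$, and any expected improvement on this value is less than $\lambda$.

(a) Extend $b^v$ to a maximal vector $q^v\le y^v$ of $P(M_v/h)$. Then $|y^v-q^v|\le1$ if $v\ni h$, and $q^v=y^v$ otherwise. Apply Property \ref{p:spare} in $M_v/h$ with $b=b^v$, $p=q^v-b^v$ and $Y=D_v$, and call the result $z^v$. Adding these vectors improves the value by at least $\frac\eta2\sum_v|z^v|$, so $\sum_v|z^v|<2\lambda/\eta$. Now $\alpha_fx_f\le(q^v_f-b^v_f)+(y^v_f-q^v_f)$, and every term of $\nu(f)$ is at most $1$. Therefore
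\[
\sum_f\alpha_fx_f\nu(f)\ \le\ 4\sum_v|z^v|+k\ =\ O(\lambda k^2+k).
\]

(b) By (a), the elements with $\nu(f)>k/2$ contribute $O(\lambda k+1)$. Let $F$ consist of the other elements in the sum, and let $m=\sum_{f\in F}\alpha_fx_f$. If $\lambda>\delta/20$, then $m\le2\phi(\alpha)/c\le2k(\lambda+1)=O(\lambda k)$.

Suppose $\lambda\le\delta/20$. Any $f\in F$ can be selected together with $h$. By Property \ref{p:need} and Lemma \ref{lem:price}(a), making room for it costs at most
\[
c\big((1-\tfrac\delta2)k+\tfrac\delta2\nu(f)\big)\ \le\ ck(1-\delta/4)\ \le\ w_f-\delta/10 .
\]
The part of the sample with intensity $\alpha x$ is being deleted, so we may inspect it at no cost. It contains a point of $F$ with probability $1-e^{-m}$. Hence $(1-e^{-m})\delta/10<\lambda\le\delta/20$, and $m<1$.
\end{proof}

\begin{lemma}\label{lem:find}
The counterexample contains a cluster.
\end{lemma}
\begin{proof}
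{\it A first approximation.}
Let $g$ attain the maximum in \eqref{eq:norm}, so that $w_g\ge1-s_g/4$. The vector $\alpha_f=\max_vK_v(g,f)$ is a deletion for $\{g\}$, and $\sum_f\alpha_fx_f\le k$. By Lemma \ref{lem:price}(b), $\phi(\alpha)\le ck(1-s_g/2)$. Let $\lambda$, $b^v$ and $\nu$ be as in Lemma \ref{lem:second} for this deletion. Then
\[
0<\lambda\le c+(ck-1)-s_g/4 .
\]
So $\lambda$ and $s_g$ are $O(1/k)$, and $\phi(\alpha)>w_g-c\ge1-O(1/k)$. Since $\phi_f\le c-c(1-w_f)/2$, it follows that
\[
\sum_f\alpha_fx_f=k-O(1),\qquad \sum_f\alpha_fx_f(1-w_f)=O(1).
\]
Let $N$ be the set of elements that are adjacent to $g$ and have weight at least $1-\delta/10$. We have $\alpha=1$ on $N$. The last display and Lemma \ref{lem:second} give
\begin{equation}\label{eq:N}
x(N)=k-O(1),\qquad \sum_{h\in N}x_h(1-w_h)=O(1),\qquad\sum_{h\in N}x_h\nu(h)=O(k).
\end{equation}

\noindent{\it Most pairs in $N$ are adjacent.}
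Fix $h\in N$. We consider selecting $h$ in place of $g$. For each $v\ni h$, Property \ref{p:need} gives a maximal vector $\hat b^v\le b^v$ of $P(M_v/h)$ that removes $\need_{M_v}(h,b^v|_{D_v})$ from $D_v$. This is at most $\need_{M_v/g}(h,b^v|_{D_v})$, so in total at most $\nu(h)$ is removed from the sets $D_v$. Let $\beta$ be the total removed outside the sets $D_v$.

To bound $\beta$, extend $\hat b^v$ to a maximal vector $q^v\le y^v$ of $P(M_v/h)$. By the maximality of $\hat b^v$, no coordinate with $\hat b^v_f<b^v_f$ increases. So $y^v-q^v\ge b^v-\hat b^v$, while $|y^v-q^v|\le1$. By Lemma \ref{lem:price}(a), the vectors $q^v$ define a deletion for $\{h\}$ of cost at most $c(k-\delta\beta/2)$. By Lemma \ref{lem:second} this cost exceeds $w_h-c$. Therefore $\beta=O(1+k(1-w_h))$.

Now apply $\alpha$, and also remove the vectors $b^v-\hat b^v$. This is a deletion for $\{h\}$ that removes all of $N$ and costs at most $c(k+\nu(h)+\beta)$. Lemma \ref{lem:second}(b), applied to this deletion, gives
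$a_N(h)=O(1+k(1-w_h)+\nu(h))$. By \eqref{eq:N},
\begin{equation}\label{eq:aN}
\sum_{h\in N}x_ha_N(h)=O(k).
\end{equation}

\noindent{\it Adjusting the boundary.}
Put $\out(C)=\sum_{h\in C}x_h(k-\inn_C(h))\ge0$. Since $\inn_N(h)\ge x(N)-a_N(h)$, we have $\out(N)=O(k)$. Start from $C=N$ and repeat the following moves as long as possible: remove an element $e\in C$ with $\inn_C(e)<0.4k$, or add a heavy element $e\notin C$ with $\inn_C(e)>0.6k$. By the symmetry of the $K_v$, these moves change $\out(C)$ by
\[
x_e\big(2\inn_C(e)-k-kx_e\big)\qquad\text{and}\qquad x_e\big(k-2\inn_C(e)-kx_e\big),
\]
respectively. Both are at most $-0.2kx_e$. So the process stops, and the total mass moved is $O(1)$. The final set satisfies (C2) and (C3). It differs from $N$ by mass $O(1)$, so \eqref{eq:N} and \eqref{eq:aN} give (C1).
\end{proof}

\noindent{\it Proof of Theorem \ref{th:main}.}
A smallest counterexample to \eqref{eq:claim} contains a cluster by Lemma \ref{lem:find}, and then satisfies $V\ge\Phi$ by Lemma \ref{lem:cluster}. This contradiction proves \eqref{eq:claim}. The theorem is the case $\zeta=0$, where $\Phi=c\,w\cdot x$. \qed

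\begin{thebibliography}{99}
\bibitem{aw} M.~Adamczyk and M.~W{\l}odarczyk. Random order contention resolution schemes. In {\it FOCS}, 2018.
\bibitem{adsy} S.~Agrawal, Y.~Ding, A.~Saberi and Y.~Ye. Correlation robust stochastic optimization. In {\it SODA}, 2010.
\bibitem{bz} S.~Bruggmann and R.~Zenklusen. An optimal monotone contention resolution scheme for bipartite matchings via a polyhedral viewpoint. {\it Math. Program.}, 191, 2022.
\bibitem{chanlau} Y.~H. Chan and L.~C. Lau. On linear and semidefinite programming relaxations for hypergraph matching. {\it Math. Program.}, 135, 2012.
\bibitem{cvz10} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. In {\it FOCS}, 2010.
\bibitem{cvz14} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen. Submodular function maximization via the multilinear relaxation and contention resolution schemes. {\it SIAM J. Comput.}, 43, 2014.
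\bibitem{cz} Y.~Cong and Y.~Zhao. Integrality-gap bounds for weighted matchoids and matroid intersection. arXiv:2609.21477, 2026.
\bibitem{edmonds} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In {\it Combinatorial Structures and Their Applications}, 1970.
\bibitem{furedi} Z.~F\"uredi. Maximum degree and fractional matchings in uniform hypergraphs. {\it Combinatorica}, 1, 1981.
\bibitem{fks} Z.~F\"uredi, J.~Kahn and P.~D. Seymour. On the fractional matching polytope of a hypergraph. {\it Combinatorica}, 13, 1993.
\bibitem{mmz} W.~Ma, C.~MacRury and J.~Zhang. Online contention resolution schemes for network revenue management and combinatorial auctions. arXiv:2403.05378, 2024.
\bibitem{mnv} C.~MacRury, P.~Nuti and J.~Vondr\'ak. Prophet inequalities and online contention resolution for matchoids. arXiv:2609.20939, 2026.
\bibitem{nv} P.~Nuti and J.~Vondr\'ak. Towards an optimal contention resolution scheme for matchings. In {\it IPCO}, 2023.
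\bibitem{yan} Q.~Yan. Mechanism design via correlation gap. In {\it SODA}, 2011.
\end{thebibliography}

\appendix
\section{Properties of a single matroid}\label{app:matroid}

\paragraph{Property \ref{p:need}.}
By Edmonds' theorem \cite{edmonds}, every maximal vector of a matroid polytope below $b$ has total $|b|-\max_U(b(U)-r(U))$. Applying this to the rank function $r(U\cup J)-|J|$ of $M/J$ gives the first statement. For the second, take a maximal vector below $b|_Y$ and extend it to a maximal vector below $b$. The extension cannot change the coordinates in $Y$. The third statement follows from $b(U)\le r(U)$. \qed

\paragraph{Property \ref{p:kernel}.}
Extend $y$ to a point $\tilde y\ge y$ of the base polytope. Swap rounding \cite{cvz10} gives a random base $B$ with $\Pr(e\in B)=\tilde y_e$ and $\Pr(e,f\in B)\le\tilde y_e\tilde y_f$ for $e\ne f$. Put $K(e,e)=1$ and
\[
K(e,f)=1-\frac{\Pr(e,f\in B)}{\tilde y_e\tilde y_f}\qquad(e\ne f).
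\]
This matrix is symmetric, has entries in $[0,1]$, and satisfies (iii). The vector $(1-K(e,\cdot))\tilde y$ is the expectation of $1_{B\setminus\{e\}}$ given $e\in B$, which proves (ii). It also shows that for $T\ni e$,
\[
\sum_{f\in T}\tilde y_fK(e,f)=1+\tilde y(T)-\E\big[\,|B\cap T|\ \big|\ e\in B\big].
\]
If $\tilde y(T)=r(T)$, then $|B\cap T|=r(T)$ almost surely, and the right side equals $1$. This applies to the whole ground set, which proves (i). It also applies to any $T\ni e$ with $y(T)=r(T)$. Comparing the two sums gives $K(e,f)=0$ for $f\notin T$, and (iv) follows by symmetry. \qed

\paragraph{Property \ref{p:spare}.}
Take a maximal $z$ with $0\le z\le\frac14b|_Y$ and $b+z\in P(M)$. Let $T$ be the union of all sets that are tight for $b+z$. Then $T$ is tight, and $z_f=b_f/4$ for $f\in Y\setminus T$. Put $\sigma=r(T)-(b+p)(T)\ge0$, so that $z(T)=\sigma+p(T)$.

Let $b'$ and $p'$ be the restrictions of $b$ and $p$ to the complement of $T$. Since $T$ is tight for $b+z$, we have $b'\in P(M/T)$. Since $b+p\in P(M)$, we have $(b'+p')(U)\le r_{M/T}(U)+\sigma$ for all $U$. By Property \ref{p:need}, there is a vector $0\le p''\le p'$ with $|p''|\ge|p'|-\sigma$ and $b'+p''\in P(M/T)$.

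Let $K$ be the matrix of Property \ref{p:kernel} for $b'+p''$ in $M/T$. If $p''_f>0$, then $b|_T+(1-K(f,\cdot))b'+1_f\in P(M)$. Hence $\need_M(f,b|_Y)\le\sum_{e\in Y\setminus T}b_eK(f,e)$, and by symmetry and (i),
\[
\sum_fp''_f\need_M(f,b|_Y)\ \le\ b(Y\setminus T)\ =\ 4z(Y\setminus T).
\]
The rest of $p$ has mass at most $p(T)+\sigma=z(T)$, and each need is at most $1$. So $\sum_fp_f\need_M(f,b|_Y)\le4|z|$. Scaling $z$ down gives equality. \qed

\section{Proof of Property \ref{p:furedi}}\label{app:furedi}
Form a hypergraph with one vertex for each $v$-class, for all $v$, and view $h\in C$ as the edge consisting of its $k$ classes. Two edges meet exactly when the elements are adjacent. Let $\ell_u\le1$ be the mass of the edges through the vertex $u$, and $\ell_{uu'}$ the mass of those through both $u$ and $u'$. Sums over $u\ne u'$ run over ordered pairs that lie in a common edge.

Put $\chi(h)=\sum_{f\in C}x_f(|h\cap f|-1)_+$. Counting the edges that meet $h$ gives $\mu-a_C(h)=k-d(h)-\chi(h)$, so
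\begin{equation}\label{eq:count}
\mu=k+\bar a-\bar d-\bar\chi .
\end{equation}
Since $(j-1)_+\ge j(j-1)/k$ for integers $0\le j\le k$, the Cauchy--Schwarz inequality gives
\[
k\mu\bar\chi\ \ge\ \sum_{u\ne u'}\ell_{uu'}^2\ \ge\ \frac{\big(\sum_{u\ne u'}\ell_{uu'}\ell_u\ell_{u'}\big)^2}{S},\qquad S=\sum_{u\ne u'}\ell_u^2\ell_{u'}^2 .
\]
Using $\ell_u\ell_{u'}\ge1-(1-\ell_u)-(1-\ell_{u'})$ within each edge, the sum in the numerator is at least $\mu k(k-1)(1-2\bar d/k)\ge0$.

In a matroid intersection, the vertices of each of the $k$ matroids satisfy $\sum\ell_u^2\le\mu$, and no edge contains two of them. So $S\le k(k-1)\mu^2$, and
\[
\bar\chi\ \ge\ \frac{(k-1)(1-2\bar d/k)^2}{\mu}.
\]
In a general matchoid, $\sum_u\ell_u^2\le k\mu$ and $\sum_u\ell_u^4=\sum_hx_h\sum_{u\in h}\ell_u^3\ge\mu(k-3\bar d)$. So $S\le k^2\mu^2-\mu(k-3\bar d)$, and
\[
\bar\chi\ \ge\ \frac{(k-1)^2(1-2\bar d/k)^2}{k\mu-1+3\bar d/k},\qquad\text{where } k\mu-1=k(k-1)+k(\mu-\rho).
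\]
Put $t=(\mu-\rho)_+/(k-1)$. With the respective value of $\rho$, both bounds imply
\[
\bar\chi\ \ge\ (k-\rho)\,\frac{(1-2\bar d/k)^2}{1+t+\bar d/k}\ \ge\ k-\rho-\frac{5\bar d}{k}-t ,
\]
because $k-\rho\le1$. By \eqref{eq:count}, $\mu-\rho\le\bar a-(1-5/k)\bar d+t$. If $t>0$, this gives $(k-2)t\le\bar a$. So $t\le\bar a$ in every case, and the property follows. \qed

\end{document}
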